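\documentclass[12pt,reqno,a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\be}{\mathbf e}
\newcommand{\wl}{w^{\rm lin}}
\let\Re\relax\DeclareMathOperator{\Re}{Re}
\let\Im\relax\DeclareMathOperator{\Im}{Im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Non-unique wave maps]{Non-unique finite-energy wave maps into every non-flat target}
\author{Claude}
\date{Autonomous unpublished manuscript}

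\begin{document}

\begin{abstract}
Finite-energy wave maps on $\R^{1+d}$, $d\ge3$, are known to be non-unique for
spheres and for certain other rotationally symmetric targets. We prove
non-uniqueness for every target which is not flat, the hyperbolic plane
included, and among maps with values in an arbitrarily small ball. From a single
datum, lying in $H^s\times H^{s-1}$ for all $s<d/2$, we construct a continuum of
energy-conserving solutions. Each is a strong limit of classical solutions. More
precisely, if the datum is smoothed at scale $\delta$, then there is a
\emph{critical exponent} $a$: perturbations of size $\delta^b$, $b>a$, do not
affect the limit, while perturbations of size $\delta^a$ reach every solution in
the family.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In three or more space dimensions, the Cauchy problem for wave maps can have
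several solutions of finite energy \cite{Sha88,ST94,CST98,Wid15}. The known
examples are built from special harmonic maps and self-similar solutions. They
need a particular target, such as a sphere, and they cover a large part of it.
The elliptic theory suggests that this is no accident, since a harmonic map with
values in a small ball is smooth and is determined by its boundary values
\cite{HKW77,JK79}. One is led to ask whether a geometric hypothesis, such as
negative curvature or small range, restores uniqueness for wave maps. To our
knowledge, the question was open even for the hyperbolic plane, in every
dimension $d\ge3$.

We show that the only such hypothesis is flatness. Let $N$ be a smooth
Riemannian manifold of dimension $n$. In a chart, a wave map
$\phi:[0,1]\times\R^d\to N$ solves
\begin{equation}\label{eq:wm}
\Box\phi^i+\Gamma^i_{jl}(\phi)\,Q(\phi^j,\phi^l)=0,\qquad
Q(f,f'):=\p_tf\,\p_tf'-\nabla f\cdot\nabla f',
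\end{equation}
where $\Box=\p_t^2-\Delta$. We write $\phi[t]=(\phi(t),\p_t\phi(t))$ and
$\p=(\p_t,\nabla)$. A \emph{finite-energy solution} is a distributional solution
with values in a compact subset of the chart and with
$\phi[\cdot]\in C([0,1];H^1\times L^2)$.

\begin{theorem}\label{thm:main}
Let $d\ge3$. Let $p\in N$ be a point where the curvature tensor is not zero, and
let $\mathcal O$ be a neighborhood of $p$. In a suitable chart centered at $p$
and contained in $\mathcal O$, there is a compactly supported datum
\[
\phi_{\rm in}\in H^s\times H^{s-1}(\R^d)\quad\text{for all }s<d/2,
\]
smooth away from the origin, for which the following hold.
\begin{enumerate}
\item \emph{(Non-uniqueness)} There are $c_0>0$ and pairwise distinct
finite-energy solutions $\phi_c$, $c\in[-c_0,c_0]$, with
$\phi_c[0]=\phi_{\rm in}$. They are locally Lipschitz away from $(t,x)=(0,0)$,
and $\phi_c[\cdot]\in C([0,1];H^s\times H^{s-1})$ for all $s<d/2$. They conserve
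energy, and their energy-momentum tensors are divergence free.
\item \emph{(Threshold)} There are $a,L>0$, a dimensionless Sobolev norm
$\|\cdot\|_{Y_\delta}$, and smooth compactly supported data
$\phi^\delta_{\rm in}\to\phi_{\rm in}$ in $H^1\times L^2$ as $\delta\to0^+$, with
the following property. Let $\psi^\delta$ be smooth and supported in
$\{|x|\le L\delta\}$, and let $\phi^\delta$ be the classical solution with datum
$\phi^\delta_{\rm in}+\psi^\delta$.
\begin{enumerate}
\item If $\|\psi^\delta\|_{Y_\delta}=O(\delta^b)$ for some $b>a$, then
$\phi^\delta\to\phi_0$.
\item For every $c\in[-c_0,c_0]$ there is a choice of $\psi^\delta$ with
$\|\psi^\delta\|_{Y_\delta}=O(\delta^a)$ for which $\phi^\delta\to\phi_c$.
\end{enumerate}
In both cases $\phi^\delta$ exists on $[0,1]$ for small $\delta$, and
$\phi^\delta[\cdot]$ converges in $C([0,1];H^1\times L^2)$.
\end{enumerate}
\end{theorem}

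The hypothesis on $N$ cannot be dropped. If the curvature vanishes near $p$, then
\eqref{eq:wm} is the linear wave equation in Euclidean coordinates, and solutions
with values near $p$ are unique. The range of $s$ is sharp up to the endpoint,
since the problem is locally well-posed for $s>d/2$ \cite{KM95,KS97}. By part
(2), no admissibility criterion which holds for all strong limits of classical
solutions can single out one of the $\phi_c$.

The plan of the proof is taken from the work of Albritton, Colombo and Mescolini
\cite{ACM25} on the inviscid limit for the forced 2D Euler equations. There, a
background is unstable in similarity variables, a regularization confines its
effect to a short initial layer, and the solution is steered through the layer
onto the growing mode. For wave maps there is no force with which to manufacture
an unstable background, and we have to find an exact one inside a small ball of
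an arbitrary target. The components of the proof are
\begin{itemize}
\item a standing wave along a geodesic which is unstable at small amplitude,
\item a slow change of its frequency, which makes it discretely self-similar,
\item a controllability argument across the initial layer, and
\item a nonlinear argument in Sobolev spaces adapted to the light cone.
\end{itemize}

\subsection{The geodesic background}\label{sec:background}

The sectional curvatures determine the curvature tensor. Hence there is a unit
vector $X\in T_pN$ whose Jacobi operator is not zero. Let
$y=(y^0,\dots,y^{n-1})$ be Fermi coordinates along the geodesic with initial
velocity $X$. The geodesic is the axis $y^0\be_0$, and the Christoffel symbols
vanish on it. Linearizing the geodesic equation shows that
\[
\cR(y^0)^i_j:=\p_j\Gamma^i_{00}(y^0\be_0)
\]
is the Jacobi operator in a parallel orthonormal frame. Thus $\cR$ is symmetric
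and $\cR(0)\ne0$. Fix $\eps_0>0$ such that $\{|y|\le4\eps_0\}$ lies in the chart
and in $\mathcal O$.

If $\Box z=0$ and $|z|\le2\eps_0$, then $z\be_0$ is a wave map; see \cite{Sid89}
for these \emph{geodesic solutions}. The map $z\be_0+w$ is a wave map if and only
if
\begin{equation}\label{eq:w}
\Box w+Vw=\cN(w),\qquad V:=Q(z,z)\,\cR(z),
\end{equation}
where, with all Christoffel symbols evaluated at $z\be_0+w$,
\begin{equation}\label{eq:N}
\cN(w):=-\big(\Gamma_{00}-\cR(z)w\big)Q(z,z)-2\Gamma_{0l}\,Q(z,w^l)
-\Gamma_{jl}\,Q(w^j,w^l).
\end{equation}
Every term of $\cN$ is at least quadratic in $(w,\p w)$.

Our background is the free wave
\begin{equation}\label{eq:z}
z(t,x):=\Re\int_{S^{d-1}}h(t+x\cdot\theta)\,g(\theta)\,d\theta,\qquad
h(s):=s^{i\omega}\mathbf 1_{s>0},
\end{equation}
where $g$ is real and smooth and $\omega$ is large. It is \emph{discretely
self-similar}:
\[
z(\Lambda t,\Lambda x)=z(t,x),\qquad \Lambda:=e^{2\pi/\omega}.
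\]
Let $\cE:=\dot H^1\times L^2(\R^d;\mathbb C^n)$. The profile of a function $w$ at
time $t>0$ is
\[
w^\sharp(t):=\big(w(t,t\,\cdot),\,t\,\p_tw(t,t\,\cdot)\big),\qquad
\|w^\sharp(t)\|_\cE=t^{1-d/2}\|\p w(t)\|_{L^2}.
\]
For the linearized equation
\begin{equation}\label{eq:lin}
\Box w+Vw=0,
\end{equation}
let $M:\cE\to\cE$ be the map $w^\sharp(1)\mapsto w^\sharp(\Lambda)$. It is
invertible, and by scaling $w^\sharp(\Lambda^{j+1})=Mw^\sharp(\Lambda^j)$ for all
$j\in\Z$. We fix an integer $k>d/2$ throughout.

\begin{proposition}\label{pro:spectral}
One can choose $g$, with $\|g\|_{L^1}\le\eps_0$, and $\omega$ so that $M$ has
spectral radius $\Lambda^a$ with $a>k$. Its spectrum on the circle
$\{|\mu|=\Lambda^a\}$ consists of finitely many isolated eigenvalues of finite
algebraic multiplicity; let $P$ be their Riesz projection. For every $b>a$,
solutions of \eqref{eq:lin} satisfy
\begin{equation}\label{eq:growth}
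\|w^\sharp(t)\|_\cE\le C_b\,(t/t_0)^b\,\|w^\sharp(t_0)\|_\cE,\qquad 0<t_0\le t.
\end{equation}
There is $a'\in(k,a)$ such that \eqref{eq:growth} holds with $b=a'$ whenever
$t_0\in\Lambda^\Z$ and $Pw^\sharp(t_0)=0$.
\end{proposition}

We fix such $g$ and $\omega$. We also fix an eigenvalue $\mu$ with
$|\mu|=\Lambda^a$ and an eigenvector $\Phi$ with $\Re\Phi\ne0$. Let $\wl$ be the
solution of \eqref{eq:lin} with $(\wl)^\sharp(\Lambda^j)=\mu^j\Phi$. Its profile
has size $t^a$, so $\wl$ has zero Cauchy data at $t=0$. Near the origin, the
solutions in Theorem~\ref{thm:main} will be
\[
\phi_c=z\be_0+c\Re\wl+O(t^{2a}).
\]

\subsection{The regularization and the critical exponent}

Let $\chi:\R\to[0,1]$ be smooth, with $\chi(s)=0$ for $s\le1/2$ and $\chi(s)=1$
for $s\ge1$. For $\delta>0$, define $z^\delta$ by \eqref{eq:z} with $h$ replaced
by $h^\delta(s):=\chi(s/\delta)h(s)$. We put $h^0=h$ and $z^0=z$, and we write
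$V^\delta$ and $\cN^\delta$ for the corresponding terms of \eqref{eq:w}. For
$\delta>0$, the \emph{modified background} $z^\delta$ is a smooth free wave, and
\begin{equation}\label{eq:agree}
z^\delta=z\quad\text{on }\{|x|\le t-\delta\}.
\end{equation}
The instability is therefore switched on at time $t\sim\delta$. From then until
time $1$ it amplifies by $\delta^{-a}$, which explains the exponent in
Theorem~\ref{thm:main}(2).

\subsection{The dimensionless norms}

The norm in Theorem~\ref{thm:main} is
\[
\|(\psi_0,\psi_1)\|_{Y_\delta}:=
\|(\psi_0(\delta\,\cdot),\delta\psi_1(\delta\,\cdot))\|_{H^{k+1}\times H^k}.
\]
Given $L\ge1$ and $0\le\delta\le1/L$, put $\rho=\rho(t):=t+L\delta$. We say that a
function is \emph{cone-supported} if it vanishes for $|x|>\rho(t)$. For such
functions we use the norms
\[
\|w\|_t:=\sum_{j=0}^k\rho^{j+1-d/2}\|\nabla^j\p w(t)\|_{L^2},\qquad
|F|_t:=\sum_{j=0}^k\rho^{j+2-d/2}\|\nabla^jF(t)\|_{L^2}.
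\]
The Poincar\'e and Sobolev inequalities give
$\|w(t)\|_{L^\infty}+\rho\|\p w(t)\|_{L^\infty}\le C\|w\|_t$. For $\delta>0$,
$\|w\|_0$ is comparable to $\|w[0]\|_{Y_\delta}$. Outside
Section~\ref{sec:spectral}, constants may depend on $N$, $g$, $\omega$ and $L$,
but never on $\delta$.

\subsection{Strategy of the proof}

\subsubsection{The instability}
Near $(t,x)=(1,0)$, at length scale $1/\omega$, the background looks like a
standing wave $\eps\cos t\;e(x)$ with $\Delta e+e=0$. We take $e$ to be a long,
narrow beam, close to $\cos x_1$ on its core. There,
\[
V\approx\tfrac12\eps^2(\cos2x_1-\cos2t)\,\cR(0).
\]
The term $\cos2t$ is in parametric resonance with waves of frequency $1$, for
either sign of the curvature. The term $\cos2x_1$ is resonant only with waves
travelling along the axis, and we avoid it by working with waves at a small angle
to the axis.

The difficulty is to find a true eigenvalue, rather than transient growth, for a
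potential which decays in space. When $\cR$ is frozen at $\cR(0)$, a conjugation
symmetry reduces this to showing that the \emph{norm} of one compact operator
exceeds $1$, and a trial function suffices. The symmetry is lost for a general
target. We therefore choose the width of the beam so that only boundedly many
modes feel the resonance as $\eps\to0$. The eigenvalue then survives by Hurwitz's
theorem.

\subsubsection{The initial layer}
The eigenvector $\Phi$ is not smooth, and its support may reach the region where
$z^\delta\neq z$. We replace it by a smooth profile with the same unstable
component.

\begin{proposition}[The initial layer]\label{pro:layer}
There are $\Psi\in C_c^\infty(B_1)$ with $P\Psi=\Phi$, and constants $L_0,L\ge1$,
with the following property. Let $\delta>0$ be small, let $|c|\le1$, and let
$t_1=\Lambda^{-j}\in[L_0\delta,\Lambda L_0\delta)$ with $j\in\Z$. Then
$\Box w+V^\delta w=\cN^\delta(w)$ has a smooth solution on $[0,t_1]$, supported
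in $\{|x|\le L\delta\}$, such that
\[
w^\sharp(t_1)=c\Re(\mu^{-j}\Psi),\qquad
\sup_{0\le t\le t_1}\|w[t]\|_{Y_\delta}\le C\delta^a.
\]
Moreover, $w[t_1]$ is supported in $\{|x|\le t_1-\delta\}$.
\end{proposition}

\subsubsection{Nonlinear evolution}
The background is only Lipschitz across the light cone, whereas $\cN$ must be
estimated in $H^k$. The perturbation vanishes outside the cone, however, so
Hardy's inequality compensates for the missing derivatives.

\begin{proposition}[Nonlinear evolution]\label{pro:nonlinear}
For every $b\ge a$ there is $c_1>0$ with the following property. Let
$\delta\in[0,1/L]$ and $t_1\in[0,1)$. Let $v$ be a real cone-supported solution of
$\Box v+V^\delta v=0$ on $(t_1,1]$ with $A:=\sup_t\rho^{-b}\|v\|_t\le c_1$. Then
there is a cone-supported solution $w$ of $\Box w+V^\delta w=\cN^\delta(w)$ on
$(t_1,1]$ such that $w-v$ has zero data at $t_1$ and
\[
\|w-v\|_t\le CA^2\rho^{2b}.
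\]
If $v$ is supported in $\{|x|\le t-\eta\}$ for some $\eta>0$, then so is $w$.
\end{proposition}

\begin{remark}
The datum $\phi_{\rm in}$ has arbitrarily small oscillation, but it is not
continuous at the origin. We do not know whether continuous data can give
non-uniqueness. The energy-critical dimension $d=2$ is not covered, because
$\p z$ then fails to be square integrable. We make no claim about perturbations
which are $o(\delta^a)$ but not $O(\delta^b)$ for any $b>a$, since $M$ may have
Jordan blocks.
\end{remark}

\subsection{Further context and motivation}

\subsubsection{Weak wave maps}
Shatah \cite{Sha88} constructed global weak solutions and self-similar
singularities for sphere targets. Self-similar solutions lead to non-uniqueness
for $S^3$ and for other rotationally symmetric targets; see Shatah and
Tahvildar-Zadeh \cite{ST94}, Cazenave, Shatah and Tahvildar-Zadeh \cite{CST98},
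and Germain \cite{Ger08}. The examples of \cite{CST98} include specially designed
targets of negative curvature when $d\ge7$. Widmayer \cite{Wid15} proved
non-uniqueness for maps $\R^{1+3}\to S^2$, and D'Ancona and Georgiev \cite{DG05}
obtained non-uniqueness below the energy space when $d=2$. These are the closest
results to Theorem~\ref{thm:main} that we know. For semilinear wave equations,
Qu and Zhang \cite{QZ26} recently constructed non-unique solutions in a
generalized, singular sense. In the positive direction, there is the small data
theory at the regularity $\dot H^{d/2}$ \cite{Tao01,Tat05}, unconditional
uniqueness at that regularity for $d\ge4$ \cite{MP12}, and weak-strong uniqueness
\cite{Str99}.

\subsubsection{Instability and selection}
That instability in similarity variables produces non-uniqueness is an idea of
Jia and \v Sver\'ak \cite{JS15} and Vishik \cite{Vis18}; see also \cite{ABC22}.
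Passing from an unstable steady state to an unstable self-similar solution by a
singular perturbation is due to Vishik, and our Lemma~\ref{lem:strong} is a
discrete-time version of arguments in \cite[Appendix A]{ACM25}. The form of
Theorem~\ref{thm:main}(2) and the control of the initial layer come from
\cite{ACM25}. There, controllability follows from backward uniqueness for a
parabolic equation; here we can simply solve backward in time. For the 2D Euler
equations, the force was recently removed in \cite{Cho26,Coi26,HQSZ26}. We do not
use those constructions.

\subsubsection{Parametric resonance}
Oscillating coefficients are a classical source of non-uniqueness for linear
hyperbolic equations \cite{CJS87}, and time-periodic potentials can produce
exponential growth \cite{CPR09}. In those works the coefficients are chosen
freely, whereas ours must come from a small free wave. The instability of
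Section~\ref{sec:spectral} is a relative of the mirrorless oscillation in
degenerate four-wave mixing, known in optics \cite{YP77}.

\section{Spectral problem}\label{sec:spectral}

In this section we prove Proposition~\ref{pro:spectral}. The abstract lemmas that
we use are proved in Appendix~\ref{sec:appendix}.

\subsection{The standing wave}

Write $x=(x_1,x')$. Let $(r,\varphi)$ be polar coordinates in the plane of
$(x_2,x_3)$, and let $x''=(x_4,\dots,x_d)$, which is absent if $d=3$. Fix a
radial function $g_0\in C_c^\infty(\R^{d-1})$, supported in $\{|\eta|\le1/2\}$,
with $g_0\ge0$ and $\int g_0=1$. For $R\ge1$, define
\[
e(x):=\int_{\R^{d-1}}\cos\Big(x_1\sqrt{1-|\eta|^2/R^2}\Big)\,
e^{ix'\cdot\eta/R}\,g_0(\eta)\,d\eta,\qquad I:=e^2+|\nabla e|^2.
\]
Then $e(x)=\int_{S^{d-1}}e^{ix\cdot\theta}g_R\,d\theta$ for a smooth even
probability density $g_R$. Both $e$ and $I$ are real and do not depend on
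$\varphi$.

\begin{lemma}\label{lem:beam}
We have $I\le1$ and, uniformly in $R$,
\begin{gather}
I^{1/2}\le C\big(1+|x'|/R+|x_1|/R^2\big)^{-1},\label{eq:beam1}\\
|e-\cos x_1|+|\nabla(e-\cos x_1)|\le C\big(|x'|/R+|x_1|/R^2+1/R\big).
\label{eq:beam2}
\end{gather}
\end{lemma}

\begin{proof}
Jensen's inequality gives $I\le1$. Put $y=x'/R$, $\zeta=x_1/R^2$, and
$\Theta(\eta)=R^2(\sqrt{1-|\eta|^2/R^2}-1)$. On $\{|\eta|\le1/2\}$, $\Theta$ is
bounded in $C^\infty$ uniformly in $R$, with $|\nabla\Theta|\le1$ and
$\nabla^2\Theta\le-1$. The functions $e$ and $\nabla e$ are sums of terms
$e^{\pm ix_1}\int e^{i(y\cdot\eta\pm\zeta\Theta)}A(\eta)\,d\eta$, with amplitudes
$A$ bounded in $C_c^\infty$. If $|y|\ge2|\zeta|$, an integration by parts bounds
these by $C/|y|$. If $|y|<2|\zeta|$, stationary phase gives
$C(1+|\zeta|)^{-(d-1)/2}$. Since $d\ge3$, this proves \eqref{eq:beam1}. For
\eqref{eq:beam2}, replace the phase by $0$ and the amplitude by its limit as
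$R\to\infty$.
\end{proof}

Let $K$ be a large integer and let $\eps$ be small depending on $K$. We choose
\begin{equation}\label{eq:parameters}
R:=K^7/\eps,\qquad m:=K^8,\qquad z_\infty:=\eps\cos t\;e(x).
\end{equation}
Then $z_\infty$ is a free wave, and
\begin{equation}\label{eq:Q}
Q(z_\infty,z_\infty)=\tfrac12\eps^2\big(e^2-|\nabla e|^2\big)
-\tfrac12\eps^2I\cos2t,\qquad |Q(z_\infty,z_\infty)|\le\eps^2I.
\end{equation}
Write
\[
V_\infty:=Q(z_\infty,z_\infty)\cR(z_\infty)=\eps^2I\,\widehat V,\qquad
Q(z_\infty,z_\infty)\cR(0)=\eps^2I\,\widehat V^0,
\]
with $\widehat V=\widehat V^0=0$ where $I=0$. If $C_0$ is the supremum of $|\cR|$
on $[-\eps_0,\eps_0]$, then
\begin{equation}\label{eq:Vhat}
|\widehat V|,\,|\widehat V^0|\le C_0,\qquad|\widehat V-\widehat V^0|\le C\eps.
\end{equation}

We work in the sector $L^2_m$ of complex-valued functions
$f(x_1,r,x'')\cos m\varphi$ in $L^2(\R^d)$. It is preserved by complex
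conjugation, by functions of $\Delta$, and by multiplication by functions
independent of $\varphi$. On this sector,
\begin{equation}\label{eq:hardym}
\|f/r\|_{L^2}\le m^{-1}\|\nabla f\|_{L^2}.
\end{equation}
For $\Re\lambda>0$, let $G_\lambda:=((\p_t+\lambda)^2-\Delta)^{-1}$ act on
$L^2(\R/2\pi\Z;L^2_m)^n$. It is the Fourier multiplier
$((\lambda+i\nu)^2+|\xi|^2)^{-1}$, $\nu\in\Z$. Define the Birman--Schwinger
operator
\[
T(\sigma):=\eps^2I^{1/2}\,G_{\eps^2\sigma}\,I^{1/2}.
\]
If $f\ne0$ and $f+T(\sigma)\widehat Vf=0$, then
$u:=-\eps^2G_\lambda I^{1/2}\widehat Vf$, with $\lambda=\eps^2\sigma$, satisfies
$I^{1/2}u=f$ and
\begin{equation}\label{eq:floquet}
\big((\p_t+\lambda)^2-\Delta+V_\infty\big)u=0.
\end{equation}
Conversely, a periodic solution $u$ of \eqref{eq:floquet} in the sector gives the
element $I^{1/2}u$ of the kernel. The same holds with $\widehat V^0$ in place of
$\widehat V$.

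\subsection{Frozen curvature}

Fix an eigenvalue $\kappa\ne0$ of $\cR(0)$.

\begin{lemma}\label{lem:frozen}
If $K$ is large and $\eps$ is small depending on $K$, then
$1+T(\sigma)\widehat V^0$ has a non-trivial kernel for some
$\sigma\in[|\kappa|/16,|\kappa|/8]$.
\end{lemma}

\begin{proof}
We look for $u$ parallel to an eigenvector of $\cR(0)$, so the potential is the
scalar $\kappa Q(z_\infty,z_\infty)$. After translating time by $\pi/2$ if
$\kappa>0$, \eqref{eq:Q} shows that it equals $U+2W\cos2t$, where
\[
U:=\tfrac12\kappa\eps^2(e^2-|\nabla e|^2),\qquad W:=\tfrac14|\kappa|\eps^2I\ge0.
\]

\textbf{Step 1: reduction to a norm.} Let $\lambda>0$. On sequences
$\mathbf u=(u_1,u_3,u_5,\dots)$ in $\ell^2(L^2_m)$, define
\[
(\cL_\lambda\mathbf u)_\nu:=(-\Delta-\nu^2+\lambda^2+2i\lambda\nu+U)u_\nu
+W(u_{\nu+2}+u_{\nu-2}),\qquad u_{-1}:=0.
\]
This is a Fourier multiplier plus a bounded self-adjoint operator. Its domain
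does not depend on $\lambda$, its adjoint is its complex conjugate, and
$\Im\langle\cL_\lambda\mathbf u,\mathbf u\rangle\ge2\lambda\|\mathbf u\|^2$. Hence
$\cL_\lambda$ is invertible, with $\|\cL_\lambda^{-1}\|\le1/(2\lambda)$, and the
inverse is norm continuous in $\lambda$. Let $Z_\lambda f$ be the first component
of $\cL_\lambda^{-1}(f,0,0,\dots)$, and put
\[
B_\lambda:=W^{1/2}Z_\lambda W^{1/2}.
\]
The operator $B_\lambda$ is compact, because $Z_\lambda$ maps into $H^2$ and $W$
tends to zero at infinity. Its adjoint is its complex conjugate.

Suppose that $\|B_\lambda\|=1$. By Lemma~\ref{lem:takagi}, there is $f\ne0$ with
$B_\lambda\bar f=-f$. Set
$\mathbf u:=-\cL_\lambda^{-1}(W^{1/2}\bar f,0,\dots)$. Then $W^{1/2}u_1=f$, so
that
\[
\cL_\lambda\mathbf u+(W\bar u_1,0,\dots)=0.
\]
This says precisely that $u:=2\Re\sum_\nu u_\nu e^{i\nu t}$ solves
$((\p_t+\lambda)^2-\Delta+U+2W\cos2t)u=0$. Also $I^{1/2}u\ne0$, since $f\ne0$.

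We have $\|B_\lambda\|\le|\kappa|\eps^2/(8\lambda)$, which equals $1$ at
$\lambda=|\kappa|\eps^2/8$. By continuity, it remains to prove that
$\|B_\lambda\|>1$ at $\lambda=|\kappa|\eps^2/16$. We fix this value of $\lambda$
and assume $\eps^2\le K^{-5}$. The constants below do not depend on $K$ or
$\eps$.

\textbf{Step 2: the trial function.} Let $r_0:=K^6/\eps$,
$q:=m/r_0=K^2\eps$, and $\beta:=\sqrt{1-q^2}$. With a fixed non-zero function
$\chi_0\in C_c^\infty(B_1)$, define
\[
\psi_j:=c_*\,e^{i(\beta+2j)x_1}\,
\chi_0\Big(\frac{\eps^2x_1}{K},\frac{\eps(r-r_0)}{K},\frac{\eps x''}{K}\Big)
\cos m\varphi,\qquad j=0,\pm1,
\]
where $c_*>0$ makes $\|\psi_j\|_{L^2}=1$. Put $E_j:=(\beta+2j)^2+q^2$. Then
$E_0=1$ and $E_{\pm1}-1=4\pm4\beta\ge2q^2$. We claim that
\begin{equation}\label{eq:quasimode}
\|(-\Delta-E_j)\psi_j\|_{L^2}\le C\eps^2/K.
\end{equation}
Indeed, an $x_1$ derivative of the cutoff costs $\eps^2/K$. Two derivatives in
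$r$ or $x''$ cost $\eps^2/K^2$, and $r^{-1}\p_r$ costs $\eps^2/K^7$. Finally,
$|m^2/r^2-q^2|\le Cq^2K^{-5}=C\eps^2/K$ on the support.

On the same support, the right-hand side of \eqref{eq:beam2} is $O(1/K)$.
Therefore $I=1+O(1/K)$ and $e^2-|\nabla e|^2=\cos2x_1+O(1/K)$ there. Thus, in
$L^2$,
\begin{equation}\label{eq:UW}
U\psi_0=\tfrac14\kappa\eps^2(\psi_1+\psi_{-1})+O(\eps^2/K),\qquad
W\psi_0=\tfrac14|\kappa|\eps^2\psi_0+O(\eps^2/K).
\end{equation}

\textbf{Step 3: the lower bound.} Let
$\mathbf u:=\cL_\lambda^{-1}(\psi_0,0,\dots)$, so that
$\|\mathbf u\|\le C\eps^{-2}$. The equations for $\nu=1,3$ give
$\|(-\Delta-\nu^2)u_\nu\|_{L^2}\le C$. Pairing with $\psi_j$ and using
\eqref{eq:quasimode}, we find
$|E_j-\nu^2|\,|\langle u_\nu,\psi_j\rangle|\le C$. In particular,
\begin{equation}\label{eq:offshell}
|\langle u_1,\psi_{\pm1}\rangle|\le C\eps^{-2}K^{-4},\qquad
|\langle u_3,\psi_0\rangle|\le C.
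\end{equation}
Now pair the equation for $\nu=1$ with $\psi_0$:
\[
1=\langle u_1,(-\Delta-1)\psi_0\rangle+(\lambda^2+2i\lambda)\langle u_1,\psi_0\rangle
+\langle u_1,U\psi_0\rangle+\langle u_3,W\psi_0\rangle.
\]
By \eqref{eq:quasimode}, \eqref{eq:UW} and \eqref{eq:offshell}, all terms on the
right except $2i\lambda\langle u_1,\psi_0\rangle$ are $O(1/K)$. Hence
$2\lambda|\langle Z_\lambda\psi_0,\psi_0\rangle|=1+O(1/K)$. Testing $B_\lambda$ on
$W^{-1/2}\psi_0$, we conclude that
\[
\|B_\lambda\|\ge\frac{|\langle Z_\lambda\psi_0,\psi_0\rangle|}
{\|W^{-1/2}\psi_0\|_{L^2}^2}
=\frac{|\kappa|\eps^2}{8\lambda}\big(1+O(1/K)\big)=2+O(1/K)>1.\qedhere
\]
\end{proof}

\subsection{Variable curvature}

Let
\[
\cD:=\{\sigma:|\arg\sigma|<\pi/4,\ |\kappa|/32<\Re\sigma<5C_0\}.
\]
Split $T=T_0\oplus T_*$, where $T_0$ acts on the mode $\nu=0$ and $T_*$ on the
modes $\nu\ne0$.

\begin{lemma}[Uniform compactness]\label{lem:compact}
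For small $\eps$ and $\sigma\in\cD$, we have $\|T_0(\sigma)\|\le CK^{-2}$ and
$\|T_*(\sigma)\|\le C$, with $C$ independent of $K$ and $\eps$. If $\sigma$ is
real, then $\|T_*(\sigma)\|\le1/(2\sigma)$. For every $K$ and $\eta>0$, there are
orthogonal projections $\Pi_\eps$, with rank bounded as $\eps\to0$, such that
\[
\sup_{\sigma\in\cD}\|(1-\Pi_\eps)T_*(\sigma)\|\le\eta.
\]
\end{lemma}

\begin{proof}
Let $\lambda=\eps^2\sigma$. Since $\Re\lambda^2\ge0$, we have
$|\lambda^2+|\xi|^2|\ge|\xi|^2$. By \eqref{eq:beam1}, $I^{1/2}\le CR/r$. So
\eqref{eq:hardym} gives
\[
\|T_0\|\le\eps^2\big\|I^{1/2}|\nabla|^{-1}\big\|^2_{L^2_m\to L^2_m}
\le C\eps^2R^2/m^2=CK^{-2}.
\]
Now let $\nu\ne0$. For real $\lambda$, the imaginary part of
$(\lambda+i\nu)^2+|\xi|^2$ is $2\lambda\nu$, which gives the bound $1/(2\sigma)$.
For $\sigma\in\cD$, factoring the symbol gives
\[
|(\lambda+i\nu)^2+|\xi|^2|\ge c\,(|\nu|+|\xi|)\big(\eps^2+||\nu|-|\xi||\big).
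\]
Therefore $T_*(\sigma)$ is the composition of a uniformly bounded operator with,
on the left,
\[
\mathsf T:=I^{1/2}\mathsf m(D),\qquad
\mathsf m(\nu,\xi):=\frac{\eps^2}{\eps^2|\nu|+||\xi|^2-\nu^2|}\le1.
\]
We show that $\mathsf T$ is the sum of an operator of arbitrarily small norm and
one whose Hilbert--Schmidt norm is bounded as $\eps\to0$. We may do this on all of
$L^2(\R^d)$ and then compress to the sector. The lemma follows, because an
operator of Hilbert--Schmidt norm $H$ is within $HJ^{-1/2}$ of its projection on
a suitable space of dimension $J$.

Let $X,Y\ge1$. We have $I^{1/2}\le C/X$ outside
$\Omega:=\{|x_1|\le XR^2,\ |x'|\le XR\}$. We have $\mathsf m\le1/X$ unless
$|\nu|\le X$ and $\xi\in\Sigma_\nu:=\{||\xi|^2-\nu^2|\le X\eps^2\}$. Up to an
error $C/X$, it is thus enough to treat
$\mathbf 1_\Omega\mathbf 1_{\Sigma_\nu}(D)$ for $1\le|\nu|\le X$. Partition
$\Sigma_\nu$ into sets
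\[
\Sigma^{(1)}\subset\{\max_{j\ge2}|\xi_j|\le Y\eps\},\qquad
\Sigma^{(j)}\subset\{|\xi_j|\ge Y\eps\},\quad j=2,\dots,d.
\]
For $j\ge2$, a line parallel to the $\xi_j$ axis meets $\Sigma^{(j)}$ in a set of
length at most $2X\eps/Y$. Apply Plancherel's theorem in the other variables, and
the Hilbert--Schmidt bound in the variable $x_j$. This gives
\[
\|\mathbf 1_{\{|x_j|\le XR\}}\mathbf 1_{\Sigma^{(j)}}(D)\|^2
\le C\cdot XR\cdot X\eps/Y=CX^2K^7/Y.
\]
On $\Sigma^{(1)}$ we have $|\xi_1|\ge1/2$ when $\eps$ is small, so
$|\Sigma^{(1)}|\le CX\eps^2(Y\eps)^{d-1}$. Since $|\Omega|\le CX^dR^{d+1}$,
\[
\|\mathbf 1_\Omega\mathbf 1_{\Sigma^{(1)}}(D)\|_{\rm HS}^2
\le C|\Omega||\Sigma^{(1)}|\le CX^{d+1}Y^{d-1}K^{7(d+1)},
\]
which does not depend on $\eps$. Choose first $X$ and then $Y$ large.
\end{proof}

Let $M_\infty:\cE\to\cE$ be the map $w[0]\mapsto w[2\pi]$ for
$\Box w+V_\infty w=0$.

\begin{proposition}[Unstable standing wave]\label{pro:standing}
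There are $K$ and arbitrarily small $\eps>0$ for which $M_\infty$ has an
eigenvalue of modulus greater than $1$.
\end{proposition}

\begin{proof}
Fix $K$ so large that Lemma~\ref{lem:frozen} applies and $C_0\|T_0\|\le1/8$. Take
$\eta=1/(8C_0)$ in Lemma~\ref{lem:compact}, and let $\sigma_*=4C_0$. By
\eqref{eq:Vhat}, the families $A_\eps=T\widehat V$ and $A^0_\eps=T\widehat V^0$
satisfy the hypotheses of Lemma~\ref{lem:hurwitz}. Hence, for arbitrarily small
$\eps$, \eqref{eq:floquet} has a periodic solution $u\ne0$ in $L^2$ with
$\Re\lambda>0$.

The integral
\[
w(t):=-\int_{-\infty}^t\frac{\sin((t-t')|\nabla|)}{|\nabla|}\,
e^{\lambda t'}(V_\infty u)(t')\,dt'
\]
converges, and $w[\cdot]$ is continuous in $H^1\times L^2$. The function
$e^{-\lambda t}w$ is periodic and equals $-G_\lambda V_\infty u=u$. So $w$ is a
non-zero solution of $\Box w+V_\infty w=0$ with
$w[2\pi]=e^{2\pi\lambda}w[0]$.
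\end{proof}

\subsection{Self-similar operator}

Fix $K$ and $\eps\le\eps_0$ as in Proposition~\ref{pro:standing}, and take
$g:=\eps g_R$ in \eqref{eq:z}.

\begin{lemma}\label{lem:z}
Let $\delta\ge0$ and $t\ge0$. Then $|z^\delta|\le\eps$ and
$|\p z^\delta|\le C/|x|$, with $C$ independent of $\omega$ and $\delta$. Away from
$\{|x|=t\}$, $z$ is smooth and $z^\delta\to z$ in $C^\infty_{\rm loc}$. Finally,
$|\p^jz^\delta(0,x)|\le C_{j,\omega}|x|^{-j}$ for all $j$.
\end{lemma}

\begin{proof}
The first bound is clear. For $\tilde g\in C^\infty(S^{d-1})$ and
$\hat x=x/|x|$, we have
\[
\int_{S^{d-1}}F(\hat x\cdot\theta)\,\tilde g\,d\theta
=\int_{-1}^1F(s)\,\gamma(\hat x,s)\,ds,
\]
where
\[
\gamma(\hat x,s):=(1-s^2)^{\frac{d-3}2}
\int_{S^{d-1}\cap\hat x^\perp}\tilde g\big(s\hat x+\sqrt{1-s^2}\,\theta'\big)\,d\theta'.
\]
Since $d\ge3$, the function $\gamma(\hat x,\cdot)$, extended by zero, has bounded
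variation, uniformly in $\hat x$. For $\delta>0$, each component of $\p z^\delta$
has the form $\Re\int(h^\delta)'(t+|x|s)\gamma\,ds$. An integration by parts
bounds it by $C\|h^\delta\|_{L^\infty}/|x|$. The case $\delta=0$ follows in the
limit.

Away from $s=0$, $h^\delta\to h$ in $C^\infty_{\rm loc}$, with bounds uniform in
$\delta$. If $|x|<t$, then $t+|x|s$ does not vanish on $[-1,1]$. If $|x|>t$, it
vanishes at an interior point, near which $\gamma$ is smooth. Localize there and
use $t+|x|s$ as the variable of integration. Then all derivatives in $(t,x)$ fall
on smooth functions. This proves the second assertion, and the third on
$\{|x|=1\}$. The general case follows from
$h^\delta(\ell s)=\ell^{i\omega}h^{\delta/\ell}(s)$.
\end{proof}

Directly from \eqref{eq:z}, $|\p z|\le C\omega/t$ on $\{|x|\le t/2\}$. Hence
$|V|\le C_\omega(t+|x|)^{-2}$ and $V\in C((0,\infty);L^d)$. Multiplication by a
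function in $L^d$ is a compact map $\dot H^1\to L^2$, with norm controlled by the
$L^d$ norm. In particular, \eqref{eq:lin} is well-posed in $\cE$ for $t>0$, in
both directions of time.

\begin{proof}[Proof of Proposition~\ref{pro:spectral}]
We magnify by the factor $\omega$ around $(1,0)$. Let
\[
z_\omega(t,x):=z\Big(1+\frac t\omega,\frac x\omega\Big)
=\Re\int_{S^{d-1}}\Big(1+\frac{t+x\cdot\theta}{\omega}\Big)_+^{i\omega}g\,d\theta,
\]
and let $V_\omega$ be its potential. As $\omega\to\infty$,
$z_\omega\to z_\infty$ in $C^1_{\rm loc}$. For $t\ge0$ we have
$|\p z_\omega|\le C$ on $\{|x|\le\omega/2\}$, and $|\p z_\omega|\le C/|x|$
everywhere by Lemma~\ref{lem:z}. Thus $|V_\omega|\le C(1+|x|)^{-2}$ uniformly in
$\omega\ge1$, and
\begin{equation}\label{eq:Vconv}
V_\omega\to V_\infty\quad\text{in }C([0,7];L^d).
\end{equation}

Let $S_0(t)$ be the free wave group on $\cE$. Write the propagator of
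$\Box+V_\omega$ from time $0$ to time $t$ as $S_0(t)(1+\mathcal K_\omega(t))$.
Then $1+\mathcal K_\omega$ solves the linear differential equation with
coefficient $S_0(-t)\mathbf V_\omega(t)S_0(t)$, where
$\mathbf V_\omega(f_0,f_1)=(0,-V_\omega f_0)$. This coefficient is compact and
norm continuous in $t$. By \eqref{eq:Vconv}, it converges in norm, uniformly on
$[0,7]$. Hence $\mathcal K_\omega(t)$ is compact, and
$\mathcal K_\omega\to\mathcal K_\infty$ in norm, uniformly on $[0,7]$.

Let $D_\Lambda(f_0,f_1):=(f_0(\Lambda\,\cdot),\Lambda f_1(\Lambda\,\cdot))$ and
$t_\omega:=\omega(\Lambda-1)\to2\pi$. Conjugating by a dilation, we see that $M$
is similar to
\[
D_\Lambda S_0(t_\omega)\big(1+\mathcal K_\omega(t_\omega)\big).
\]
The operators $D_\Lambda S_0(t_\omega)$ are contractions, and they converge
strongly to $S_0(2\pi)$. By Lemma~\ref{lem:strong} and
Proposition~\ref{pro:standing}, the spectral radius of $M$ is at least some
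$\varrho>1$ for all large $\omega$. Therefore
$a\ge\frac\omega{2\pi}\log\varrho$, and we fix $\omega$ so large that $a>k$.

By the same lemma, the spectrum outside the unit disc is discrete. So the
restriction of $M$ to $\ker P$ has spectral radius less than $\Lambda^{a'}$ for
some $a'\in(k,a)$. By scaling, the evolution of the profile between two times
with ratio at most $\Lambda$ is uniformly bounded. Both estimates now follow from
the spectral radius formula.
\end{proof}

\section{The modified background}\label{sec:modified}

We now estimate \eqref{eq:w} around $z^\delta$, uniformly in
$\delta\in[0,1/L]$, for $t\le1$.

\subsection{Multipliers in the cone}

Call a function $\mathsf a$ on $B_1$ a \emph{symbol} if
$|\nabla^j\mathsf a(\xi)|\le C(1-|\xi|)^{-j}$ for $0\le j\le k$. Smooth functions
of symbols are symbols. The space $H^j_0(B_1)$ consists of the functions in
$H^j(\R^d)$ supported in $\overline{B_1}$, and on it we have Hardy's inequality
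$\|(1-|\xi|)^{-j}f\|_{L^2}\le C\|f\|_{H^j}$. By the Leibniz rule, multiplication
by a symbol is bounded on $H^j_0(B_1)$ for $0\le j\le k$.

\begin{lemma}\label{lem:symbol}
As functions of $\xi=x/\rho$, the quantities $z^\delta$, $\rho\,\p z^\delta$ and
$\rho^2V^\delta$ are symbols, uniformly in $t$ and $\delta$.
\end{lemma}

\begin{proof}
It suffices to prove that
$|\p^jz^\delta|\le C\rho^{-1}(\rho-|x|)^{1-j}$ for $|x|<\rho$ and $j\ge1$. Since
$h^\delta$ vanishes for $s\le\delta/2$, we have
$|(h^\delta)^{(j)}(s)|\le C(s+L\delta)^{-j}$ for $s>-L\delta$. Thus
\[
|\p^jz^\delta|\le C\int_{S^{d-1}}(\rho+x\cdot\theta)^{-j}\,d\theta
\le C\int_{-1}^1(\rho+|x|s)^{-j}\,ds.
\]
This gives the claim if $|x|\le\rho/2$ or $j\ge2$. The remaining case is contained
in Lemma~\ref{lem:z}.
\end{proof}

\begin{lemma}\label{lem:N}
If $w,\tilde w$ are real and cone-supported, and $\|w\|_t,\|\tilde w\|_t$ are
small, then
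\[
|\cN^\delta(w)-\cN^\delta(\tilde w)|_t\le C(\|w\|_t+\|\tilde w\|_t)\|w-\tilde w\|_t.
\]
\end{lemma}

\begin{proof}
Rescale to the unit ball. By \eqref{eq:N}, $\rho^2\cN^\delta(w)=F(\mathsf a,f)$,
where $\mathsf a=(z^\delta,\rho\,\p z^\delta)$ is a symbol,
$f=(w,\rho\,\p w)\in H^k_0(B_1)$, and $F$ is smooth and vanishes to second order
at $f=0$. The values of $\mathsf a$ lie in a fixed compact set. Cut $F$ off outside
this set and expand it in a Fourier series,
$F=\sum_\ell e^{i\ell\cdot\mathsf a}F_\ell(f)$, with $\ell$ in a lattice. Each
$F_\ell$ vanishes to second order at $0$, and the $C^{k+2}$ norms of the $F_\ell$
decay faster than any power of $|\ell|$. Multiplication by
$e^{i\ell\cdot\mathsf a}$ has norm $O(1+|\ell|^k)$ on $H^k_0(B_1)$. Since $k>d/2$,
the Moser estimates in $H^k$ apply to each $F_\ell$. Sum over $\ell$.
\end{proof}

\subsection{Linear estimates}

The free propagator preserves the support condition, and $V^\delta$ is bounded on
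cone-supported functions in $H^k$. So Picard iteration solves
$\Box w+V^\delta w=F$ forward in time, among cone-supported functions with
$w[t]\in H^{k+1}\times H^k$, from any time $t_0$ with $\rho_0:=\rho(t_0)>0$. Below
we write $\rho'=\rho(t')$.

\begin{lemma}\label{lem:linear}
For $b>a$, cone-supported solutions satisfy
\begin{equation}\label{eq:linear}
\|w\|_t\le C\Big(\frac\rho{\rho_0}\Big)^b\|w\|_{t_0}
+C\int_{t_0}^t\Big(\frac\rho{\rho'}\Big)^b|F|_{t'}\,\frac{dt'}{\rho'}.
\end{equation}
If $\delta=0$, $F=0$, $t_0\in\Lambda^\Z$ and $Pw^\sharp(t_0)=0$, the same holds
with $b=a'$.
\end{lemma}

\begin{proof}
By Duhamel's formula we may assume that $F=0$. Put
$n_j(t):=\rho^{j+1-d/2}\|\nabla^j\p w(t)\|_{L^2}$.

We first estimate $n_0$. If $\delta=0$, the bound is \eqref{eq:growth}. Let
$\delta>0$. For $t\le\delta$ we have $|V^\delta|\le C\delta^{-2}$ in the cone, and
the energy inequality with Poincar\'e's inequality shows that $n_0$ grows by at
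most a constant factor. For $t\ge\delta$ we have $\rho\sim t$. By
\eqref{eq:agree}, the difference $V^\delta-V$ is supported, within the cone, in
$\{\rho-|x|\le(L+1)\delta\}$. It is bounded by $Ct^{-2}$. Hardy's inequality gives
\[
\|(V^\delta-V)w\|_{L^2}\le C\delta t^{-2}\|\nabla w\|_{L^2}.
\]
We treat this term as a source and use \eqref{eq:growth}. Since
$\int_\delta^\infty\delta t^{-2}\,dt=1$, Gronwall's lemma gives
$n_0(t)\le C(\rho/\rho_0)^bn_0(t_0)$.

For $1\le j\le k$, Lemma~\ref{lem:symbol} and Poincar\'e's inequality give
\begin{equation}\label{eq:triangular}
\rho^{j+2-d/2}\|\nabla^j(V^\delta w)\|_{L^2}\le C\sum_{i<j}n_i.
\end{equation}
The free energy inequality then yields
\[
n_j(t)\le\Big(\frac\rho{\rho_0}\Big)^{j+1-d/2}n_j(t_0)
+C\int_{t_0}^t\Big(\frac\rho{\rho'}\Big)^{j+1-d/2}\sum_{i<j}n_i(t')\,\frac{dt'}{\rho'}.
\]
Since $b>k>j+1-d/2$, induction on $j$ proves \eqref{eq:linear}. The last assertion
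is proved in the same way, because $a'>k$.
\end{proof}

\begin{lemma}[The growing mode]\label{lem:mode}
The solution $\wl$ is supported in $\{|x|\le t\}$, and $\|\wl\|_t\le Ct^a$, where
the norm is taken with $\delta=0$.
\end{lemma}

\begin{proof}
By construction, $\|\p\wl(t)\|_{L^2}\le Ct^{a+d/2-1}$. Let $\eta>0$, and let
$\tilde w$ solve \eqref{eq:lin} with $V$ replaced by
$V\mathbf 1_{\{|x|\ge\eta\}}$ and with $\tilde w[t_0]=\wl[t_0]$. By finite speed of
propagation, $\tilde w=\wl$ for $t\ge t_0$ and $|x|>t+\eta$. The new potential is
bounded in $L^d$ uniformly down to $t=0$. Hence $\tilde w(t)\to0$ in $\dot H^1$ as
$t_0\to0$. As $\eta$ is arbitrary, the claim about the support follows.

Letting $t_0\to0$ in Duhamel's formula gives
\[
\wl(t)=-\int_0^t\frac{\sin((t-t')|\nabla|)}{|\nabla|}(V\wl)(t')\,dt'.
\]
Suppose that $1\le j\le k$ and $n_i\le Ct^a$ for $i<j$. Then
\eqref{eq:triangular} gives $\|\nabla^j(V\wl)\|_{L^2}\le Ct^{a+d/2-j-2}$. This is
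integrable at $0$ because $a>k$. So $n_j\le Ct^a$, and we conclude by induction.
\end{proof}

\section{Initial layer: Proof of Proposition~\ref{pro:layer}}

By Lemma~\ref{lem:mode}, $\Phi$ belongs to $H^1_0(B_1)\times L^2(B_1)$. It
therefore lies in the closure in $\cE$ of the pairs in $C_c^\infty(B_1)$. The image
of these pairs under $P$ is a finite-dimensional subspace, so it is closed and
contains $P\Phi=\Phi$. This gives $\Psi$. Choose $L_0$ such that $\Psi$ is
supported in $\{|\xi|\le1-1/L_0\}$, and put $L:=2\Lambda L_0$. The prescribed
datum at time $t_1$ is then supported in
$\{|x|\le t_1-t_1/L_0\}\subset\{|x|\le t_1-\delta\}$.

Rescale $(t,x)$ by $\delta$. The background becomes
\[
z^\delta(\delta t,\delta x)
=\Re\Big(\delta^{i\omega}\int_{S^{d-1}}h^1(t+x\cdot\theta)\,g\,d\theta\Big),
\]
which is bounded in $C^j$ for every $j$, uniformly in $\delta$. The time interval
has length at most $\Lambda L_0$. The datum at its right endpoint is smooth and has
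size $O(|\mu|^{-j})=O(\delta^a)$ in $H^{k+1}\times H^k$. We solve backward in time
by the energy method in $H^{k+1}\times H^k$. For small $\delta$, the solution
exists on the whole interval and remains $O(\delta^a)$. It is smooth, because its
$C^1$ norm stays bounded. In the original variables, finite speed of propagation
confines it to $\{|x|\le2t_1\}\subset\{|x|\le L\delta\}$.\qed

\section{Nonlinear argument: Proof of Proposition~\ref{pro:nonlinear}}

Let $\mathcal G_{t_1}F$ be the solution of $\Box w+V^\delta w=F$ with zero data at
$t_1$. If $t_1=\delta=0$, it is defined by the Duhamel integral from $0$.
Lemma~\ref{lem:linear}, applied with the exponent $3b/2>a$, shows that
\begin{equation}\label{eq:G}
|F|_t\le\rho^{2b}\ \text{ for all }t\quad\Longrightarrow\quad
\|\mathcal G_{t_1}F\|_t\le C\rho^{2b}\ \text{ for all }t.
\end{equation}
In particular, the Duhamel integral converges. We solve
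\begin{equation}\label{eq:fixed}
w=v+\mathcal G_{t_1}\cN^\delta(w)
\end{equation}
among real cone-supported functions, in the norm
$\|w\|_{\mathcal X}:=\sup_t\rho^{-b}\|w\|_t$. Lemma~\ref{lem:N} and \eqref{eq:G}
give
\[
\|\mathcal G_{t_1}(\cN^\delta(w)-\cN^\delta(\tilde w))\|_t
\le C\rho^{2b}(\|w\|_{\mathcal X}+\|\tilde w\|_{\mathcal X})\|w-\tilde w\|_{\mathcal X}.
\]
Since $\rho\le2$, the right-hand side of \eqref{eq:fixed} is a contraction of the
ball of radius $2A$ when $c_1$ is small. Taking $\tilde w=0$ gives the estimate
for $w-v$. If $v$ is supported in $\{|x|\le t-\eta\}$, then so is every Picard
iterate.\qed

\section{Proof of Theorem~\ref{thm:main}}

Let $L$ be given by Proposition~\ref{pro:layer}.

\textbf{Step 1: the data.} Let $\chi_1\in C_c^\infty(\R^d;[0,1])$ equal $1$ on
$B_1$, and let $R_0\ge10$. For $\delta\in[0,1/L]$, let $\bar z^\delta$ be the free
wave with data $\chi_1(\cdot/R_0)z^\delta[0]$. Define
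\[
\phi_{\rm in}:=\bar z^0[0]\,\be_0,\qquad
\phi_{\rm in}^\delta:=\bar z^\delta[0]\,\be_0.
\]
For $t\le1$, we have $\bar z^\delta=z^\delta$ on $\{|x|\le R_0-1\}$, a set which
contains the cone. Let $|x_0|\ge R_0-1$. By Lemma~\ref{lem:z}, the data of
$\bar z^\delta$ on $B_2(x_0)$ differ by $O(1/R_0)$ in $C^{k+1}$ from $(z_*,0)$,
where $z_*$ is a constant with $|z_*|\le\eps_0$. Thus $|\bar z^\delta|\le2\eps_0$
on $[0,1]\times\R^d$, once $R_0$ is fixed large enough.

The bounds $|\p^jz(0,x)|\le C_j|x|^{-j}$ and a dyadic decomposition show that
$\phi_{\rm in}\in H^s\times H^{s-1}$ for all $s<d/2$. Since $d\ge3$,
Lemma~\ref{lem:z} and dominated convergence give
$\phi^\delta_{\rm in}\to\phi_{\rm in}$ in $H^1\times L^2$. Hence
\begin{equation}\label{eq:zconv}
\bar z^\delta[\cdot]\to\bar z^0[\cdot]\quad\text{in }C([0,1];H^1\times L^2).
\end{equation}

\textbf{Step 2: the solutions $\phi_c$.} Apply Proposition~\ref{pro:nonlinear} with
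$\delta=t_1=0$, $b=a$, and $v=c\Re\wl$. By Lemma~\ref{lem:mode}, this is allowed
for $|c|\le c_0$ with $c_0$ small. We obtain $w_c$ with
\begin{equation}\label{eq:wc}
\|w_c\|_t\le C|c|t^a,\qquad\|w_c-c\Re\wl\|_t\le Cc^2t^{2a}.
\end{equation}
Decrease $c_0$ so that $|w_c|\le\eps_0$, and set $\phi_c:=\bar z^0\be_0+w_c$.
Because $a>k$, we have $w_c[t]\to0$ in $H^{k+1}\times H^k$ as $t\to0$. So
$\phi_c[0]=\phi_{\rm in}$, and $\phi_c$ has the stated Sobolev regularity. It is
locally Lipschitz away from $(0,0)$, since $|\p z|\le C/(t+|x|)$ and $w_c\in C^1$.

At the times $t=\Lambda^{-j}$, \eqref{eq:wc} gives
\[
t^{-a}(w_c-w_{c'})^\sharp(t)=(c-c')\Re\big((\mu/|\mu|)^{-j}\Phi\big)+O(t^a)
\quad\text{in }\cE.
\]
We have $(\mu/|\mu|)^{-j}\to1$ along some sequence $j\to\infty$, and
$\Re\Phi\ne0$. Hence the $\phi_c$ are pairwise distinct.

\textbf{Step 3: proof of (2b).} Let $t_1=\Lambda^{-j}$ be as in
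Proposition~\ref{pro:layer}, and let $w^\delta$ be the solution on $[0,t_1]$ which
it provides. Put $\psi^\delta:=w^\delta[0]$. This perturbation has the required
size and support.

For $t\ge t_1$ we use the unmodified background, and the norms with $\delta=0$. Let
$v^\delta$ solve \eqref{eq:lin} with $v^\delta[t_1]=w^\delta[t_1]$. The difference
$v^\delta-c\Re\wl$ is $c$ times the real part of the solution whose profile at
$t_1$ is $\mu^{-j}(\Psi-\Phi)$. Since $P(\Psi-\Phi)=0$, Lemma~\ref{lem:linear}
gives
\begin{equation}\label{eq:vdelta}
\|v^\delta-c\Re\wl\|_t\le C|c|\,t_1^{a-a'}t^{a'},\qquad t_1\le t\le1.
\end{equation}
In particular $\|v^\delta\|_t\le C|c|t^a$. After decreasing $c_0$, we may use
Proposition~\ref{pro:nonlinear} to continue $w^\delta$ to $[t_1,1]$, with
$\|w^\delta\|_t\le C|c|t^a$. The continuation is supported in
$\{|x|\le t-\delta\}$, where $z=z^\delta$. So it also solves the equation around
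$z^\delta$. It has smooth data and is bounded in $C^1$, and therefore it is smooth.
Thus $\phi^\delta=\bar z^\delta\be_0+w^\delta$ is the classical solution with datum
$\phi^\delta_{\rm in}+\psi^\delta$.

On $[t_1,1]$, the difference $D:=w^\delta-w_c$ satisfies
\[
D=(v^\delta-c\Re\wl)-\mathcal G_0\big(\mathbf 1_{\{t<t_1\}}\cN(w_c)\big)
+\mathcal G_{t_1}\big(\cN(w^\delta)-\cN(w_c)\big).
\]
Let $\mathfrak D:=\sup_{[t_1,1]}t^{-a'}\|D\|_t$, and fix $b\in(a,a+a')$. By
\eqref{eq:vdelta} and Lemmas~\ref{lem:N} and~\ref{lem:linear},
\[
\|D\|_t\le Ct_1^{a-a'}t^{a'}+Ct_1^{2a-b}t^b+Cc_0\,\mathfrak D\,t^{a+a'}.
\]
For small $c_0$ the last term can be absorbed, and we obtain $\mathfrak D\to0$ as
$\delta\to0$. Since $a'>k$, it follows that $D[t]\to0$ in $H^{k+1}\times H^k$,
uniformly on $[t_1,1]$. On $[0,t_1]$, both $w^\delta[t]$ and $w_c[t]$ are
$O(\delta^{a+d/2-k-1})=o(1)$ in this space. Together with \eqref{eq:zconv}, this
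proves (2b).

\textbf{Step 4: proof of (1).} By Step 3, each $\phi_c$ is the limit in
$C([0,1];H^1\times L^2)$ of smooth, compactly supported wave maps, with values in a
fixed compact subset of the chart. The nonlinearity in \eqref{eq:wm} and the
energy-momentum tensor are quadratic in $\p\phi$, with coefficients continuous in
$\phi$. They therefore converge in $L^1(\R^d)$ at every time, with a uniform bound.
So $\phi_c$ is a finite-energy solution and inherits the conservation laws. The
other assertions of (1) were proved in Step 2.

\textbf{Step 5: proof of (2a).} Suppose that
$\|\psi^\delta\|_{Y_\delta}\le C\delta^b$ with $b>a$, and fix $b'\in(a,b)$. Let $v$
solve $\Box v+V^\delta v=0$ with $v[0]=\psi^\delta$. It is cone-supported, and
Lemma~\ref{lem:linear} gives $\|v\|_t\le C\delta^{b-b'}\rho^{b'}$. For small
$\delta$, Proposition~\ref{pro:nonlinear}, with $t_1=0$ and the exponent $b'$,
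yields a solution $w$ on $[0,1]$ with $w[0]=\psi^\delta$ and
$\|w\|_t\le C\delta^{b-b'}\rho^{b'}$. As before, $w$ is smooth, and
$\phi^\delta=\bar z^\delta\be_0+w$. Since $b'>k$, we have $w[\cdot]\to0$ in
$C([0,1];H^{k+1}\times H^k)$. By \eqref{eq:zconv},
$\phi^\delta\to\bar z^0\be_0=\phi_0$.\qed

\appendix
\section{Abstract spectral analysis}\label{sec:appendix}

The first lemma is a form of Takagi's factorization; see \cite{GP06}.

\begin{lemma}\label{lem:takagi}
Let $B\ne0$ be a compact operator on a closed subspace of $L^2$ which is invariant
under conjugation. Suppose that $B^*f=\overline{B\bar f}$ for all $f$. Then there
is $f\ne0$ with $B\bar f=-\|B\|f$.
\end{lemma}

\begin{proof}
The real-linear map $f\mapsto B\bar f$ is compact and has norm $\|B\|$. It is
symmetric for the real inner product $\Re\langle\cdot,\cdot\rangle$. So one of
$\pm\|B\|$ is an eigenvalue. Replacing $f$ by $if$ changes the sign.
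\end{proof}

\begin{lemma}\label{lem:hurwitz}
Let $\cD\subset\mathbb C$ be open and connected, let $\mathcal I\subset\cD$ be
compact, and let $\sigma_*\in\cD$. For small $\eps>0$, let $A_\eps$ and $A_\eps^0$
be uniformly bounded holomorphic families of operators on a Hilbert space, with
$\sup_\cD\|A_\eps-A^0_\eps\|\to0$ as $\eps\to0$. Suppose that there are orthogonal
projections $\Pi_\eps$, of rank at most $J$, such that
\[
\sup_\cD\|(1-\Pi_\eps)A^0_\eps\|\le1/4,\qquad\|A_\eps^0(\sigma_*)\|\le1/4.
\]
Suppose also that $1+A^0_\eps$ has a non-trivial kernel at some point of
$\mathcal I$. Then, along a sequence $\eps\to0$, $1+A_\eps$ has a non-trivial
kernel at some point of $\cD$.
\end{lemma}

\begin{proof}
Put $A'_\eps:=(1-\Pi_\eps)A_\eps$. Its norm is at most $1/2$ for small $\eps$, and
\[
1+A_\eps=\big(1+\Pi_\eps A_\eps(1+A_\eps')^{-1}\big)(1+A'_\eps).
\]
Let $d_\eps(\sigma)$ be the determinant of the first factor, restricted to the range
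of $\Pi_\eps$. Then $1+A_\eps(\sigma)$ has a non-trivial kernel if and only if
$d_\eps(\sigma)=0$. Define $d^0_\eps$ in the same way. These functions are
holomorphic and uniformly bounded, $d_\eps-d^0_\eps\to0$ uniformly, and
$|d^0_\eps(\sigma_*)|\ge(2/3)^J$. By Montel's theorem, along a sequence they have a
common locally uniform limit. The limit vanishes at a point of $\mathcal I$, but not
at $\sigma_*$. Hurwitz's theorem gives a zero of $d_\eps$.
\end{proof}

\begin{lemma}\label{lem:strong}
For $j\in\mathbb N\cup\{\infty\}$, let $M_j=\mathcal U_j(1+\mathcal K_j)$ act on a
Hilbert space, where $\|\mathcal U_j\|\le1$ and $\mathcal K_j$ is compact. Suppose
that $\mathcal U_j\to\mathcal U_\infty$ strongly and
$\mathcal K_j\to\mathcal K_\infty$ in norm. Then the spectrum of $M_j$ in
$\{|\mu|>1\}$ consists of isolated eigenvalues of finite algebraic multiplicity.
Every such eigenvalue of $M_\infty$ is a limit of eigenvalues of $M_j$.
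\end{lemma}

\begin{proof}
For $|\mu|>1$, we have $\mu-M_j=(\mu-\mathcal U_j)(1-A_j(\mu))$, where
\[
A_j(\mu):=\sum_{l\ge1}\mu^{-l}\,\mathcal U_j^l\,\mathcal K_j.
\]
The family $A_j$ is compact and holomorphic, and it tends to zero as
$|\mu|\to\infty$. The analytic Fredholm theorem gives the first assertion.

Strong convergence becomes norm convergence after composition with a compact
operator on the right. Hence $A_j\to A_\infty$ in norm, locally uniformly. Let
$\mu_\infty$ be an eigenvalue of $M_\infty$ with $|\mu_\infty|>1$. On a small circle
around $\mu_\infty$, the operators $(1-A_j)^{-1}$ exist and are uniformly bounded
for large $j$. Suppose that, along a subsequence, $M_j$ has no spectrum inside the
circle. The maximum principle then bounds $(1-A_j(\mu_\infty))^{-1}$ uniformly along
this subsequence. So $1-A_\infty(\mu_\infty)$ is invertible, which is a
contradiction.
\end{proof}

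\end{document}
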